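\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cf}{\mathrm{cf}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\s}{\subseteq}
\newcommand{\sq}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title{Prikry's principle at successors of singular cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $\mu$ is a singular strong limit cardinal and $2^\mu=\mu^+$ then Prikry's principle holds at $\mu^+$. In particular $\binom{\mu^{++}}{\mu^+}\nrightarrow\binom{\mu}{\mu^+}_2$. Thus a problem of Erd\H{o}s, Hajnal and Rado which is independent of \textsf{GCH} at successors of regular cardinals is decided by \textsf{GCH} at successors of singular cardinals. It follows that under \textsf{GCH} the relation $\aleph_{\omega+2}\rightarrow(\alpha)^2_2$ holds if and only if $\alpha<\aleph_{\omega+1}+\aleph_\omega$, and that no successor of a singular cardinal carries a strongly saturated ideal.
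\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Erd\H{o}s, Hajnal and Rado \cite{EHR} proved that if $2^\lambda=\lambda^+$ then some $2$-coloring of $\lambda^+\times\lambda$ has no monochromatic rectangle of full size. They could not decide whether, under \textsf{GCH}, smaller monochromatic rectangles must exist when $\lambda=\aleph_1$ \cite[Problem~12]{EHR}. For a successor cardinal $\lambda=\mu^+$, the relations at issue are
\begin{equation}\tag{$*$}
\binom{\mu^{++}}{\mu^+}\rightarrow\binom{\mu^+}{\mu^+}_2
\qquad\text{and the weaker}\qquad
\binom{\mu^{++}}{\mu^+}\rightarrow\binom{\mu}{\mu^+}_2 .
\end{equation}
The problem turned out to be independent.

\begin{theorem*}[Prikry \cite{Prikry}, Laver \cite{Laver}]
Let $\mu=\aleph_0$. It is consistent with \textsf{GCH} that both relations in $(*)$ fail. Relative to a huge cardinal, it is consistent with \textsf{GCH} that both hold.
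\end{theorem*}

Both halves extend to every regular $\mu$. Prikry's coloring has a strong property, now called \emph{Prikry's principle} (Definition~\ref{DefPrikry}), which Jensen later obtained in $L$ using a morass; see \cite{KanMorass}. Laver's proof goes through a strongly saturated ideal on $\mu^+$, produced by collapsing a huge cardinal to $\mu^{++}$ with a $\mu$-closed forcing.

Laver's construction is not available when $\mu$ is singular. One can instead carry it out at a supercompact $\mu$ and singularize $\mu$ afterwards. This was studied by Tsukuura \cite{Tsukuura}, who showed that Prikry forcing preserves $\binom{\mu^{++}}{\mu^+}\rightarrow\binom{\nu}{\mu^+}_\mu$ for every regular $\nu<\mu$. He also obtained a model in which
$$\binom{\aleph_{\omega+2}}{\aleph_{\omega+1}}\rightarrow\binom{\aleph_n}{\aleph_{\omega+1}}_{\aleph_\omega}\quad\text{for all } n<\omega .$$
These results stop just short of $(*)$, and as far as we know the following has remained open.

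\begin{question*}
Is either relation in $(*)$ consistent with \textsf{GCH} when $\mu$ is singular?
\end{question*}

We show that the answer is negative, for every singular $\mu$. At such cardinals Prikry's principle needs neither forcing nor a morass.

\begin{maintheorem}
Let $\mu$ be a singular strong limit cardinal with $2^\mu=\mu^+$. There is a coloring $c\colon\mu^{++}\times\mu^+\rightarrow\mu^+$ such that for every $A\in[\mu^{++}]^\mu$ and every $\varphi\colon A\rightarrow\mu^+$, for all sufficiently large $\beta<\mu^+$ there is $\alpha\in A$ with $c(\alpha,\beta)=\varphi(\alpha)$.
\end{maintheorem}

By Tsukuura's work, the size of $A$ cannot be lowered in general.

\smallskip

The idea of the proof is as follows. To each row $\alpha<\mu^{++}$ we attach a tree on $\mu^+$ from which the trees of all earlier rows can be read off. To each column we attach a chain of elementary submodels of size ${<}\mu$, whose union has size $\mu$. Given a row and a model, we record the first initial segment of the tree which the model does not contain. Among the rows known to the model, this ordinal can only go down as the row goes up, so it stabilizes. Since $\mu$ is singular, the chain can be taken much shorter than $A$, and so stabilization occurs for all the models at once. We can then move the row inside $A$ so that one entry of its record changes in a controlled way.

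In Section~\ref{SectionBalanced} we use this idea in its simplest form to refute the first relation in $(*)$, assuming only that $\mu$ is singular and $2^\mu=\mu^+$. Section~\ref{SectionPrikry} contains the proof of the Main Theorem.

\smallskip

Section~\ref{SectionApplications} turns to ordinary partition relations. Erd\H{o}s and Hajnal asked how far the ordinal goal in the Erd\H{o}s--Rado theorem can be raised under \textsf{GCH} \cite[Problem~10]{EH}. Baumgartner, Hajnal and Todor\v{c}evi\'c \cite{BHT} proved that \textsf{GCH} implies $\mu^{++}\rightarrow(\mu^++\xi)^2_2$ whenever $\xi<\mu$. Rebholz \cite{Rebholz} showed that this bound is optimal in $L$. For regular $\mu$ it is consistently not optimal, because a strongly saturated ideal on $\mu^+$ yields $\mu^{++}\rightarrow(\mu^+\cdot2+1)^2_2$ under \textsf{GCH} (Laver, Kanamori; see \cite{KanPart,HL}). For singular $\mu$ we obtain a complete answer. Under \textsf{GCH},
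$$\mu^{++}\rightarrow(\alpha)^2_2\quad\text{if and only if}\quad\alpha<\mu^++\mu .$$
In the same section we rule out strongly saturated ideals on $\mu^+$. Section~\ref{SectionOpen} lists some questions that remain.

\section{Preliminaries}\label{SectionPrelim}

\subsection{Notation}
We work in \textsf{ZFC}. Sums and products of ordinals are meant in the ordinal sense. The relation $\binom{\lambda^+}{\lambda}\rightarrow\binom{\tau}{\lambda}_\theta$ says that every $c\colon\lambda^+\times\lambda\rightarrow\theta$ is constant on some $A\times B$, where $A\s\lambda^+$ has order type $\tau$ and $B\in[\lambda]^\lambda$. The relation $\binom{\lambda^+}{\lambda}\nrightarrow\sq{\tau}{\lambda}_\theta$ says that some $c\colon\lambda^+\times\lambda\rightarrow\theta$ takes all $\theta$ values on every such rectangle. For $\theta\geq2$ this refutes $\binom{\lambda^+}{\lambda}\rightarrow\binom{\tau}{\lambda}_2$. We call the elements of $\lambda^+$ \emph{rows} and the elements of $\lambda$ \emph{columns}. For the arrow notation on pairs and triples see \cite{HL}.

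\begin{definition}[Prikry's principle]\label{DefPrikry}
Let $\lambda=\mu^+$. \emph{Prikry's principle holds at $\lambda$} if there is $c\colon\lambda^+\times\lambda\rightarrow\lambda$ such that for every $A\in[\lambda^+]^\mu$ and every $\varphi\colon A\rightarrow\lambda$ the set
$$\{\beta<\lambda\mid \forall\alpha\in A\ (c(\alpha,\beta)\neq\varphi(\alpha))\}$$
is bounded in $\lambda$.
\end{definition}

Taking $\varphi$ constant, we see that the principle implies $\binom{\lambda^+}{\lambda}\nrightarrow\sq{\mu}{\lambda}_\lambda$.

\smallskip

\emph{Until the end of Section~\ref{SectionApplications}, $\mu$ is a singular cardinal, $\kappa:=\cf(\mu)$, $\lambda:=\mu^+$ and $2^\mu=\lambda$.} We fix an increasing sequence $\langle\mu_i\mid i<\kappa\rangle$ of regular cardinals, cofinal in $\mu$, with $\mu_0>\kappa^+$.

By a \emph{model} we mean an elementary submodel of $(H(\lambda),\in)$. Every model contains $\mu$, and a model of size at most $\mu$ is an element of $H(\lambda)$. If $H$ is a model, $x\in H$ and $|x|\s H$, then $x\s H$.

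\subsection{The rows}
For each nonzero $\alpha<\lambda^+$ fix a surjection $e_\alpha\colon\lambda\rightarrow\alpha$. Define trees $T_\alpha\s{}^{<\omega}\lambda$ by recursion: $T_0:=\{\emptyset\}$ and, for $\alpha>0$,
$$T_\alpha:=\{\emptyset\}\cup\{\langle\iota\rangle^\smallfrown s\mid \iota<\lambda,\ s\in T_{e_\alpha(\iota)}\}.$$
By induction, $T_\alpha$ is well-founded of rank $\alpha$. Hence these trees are pairwise distinct. For $\gamma<\lambda$, the \emph{trace} of $\alpha$ at $\gamma$ is
$$t_\alpha(\gamma):=T_\alpha\cap{}^{<\omega}\gamma\in H(\lambda).$$
The following properties are immediate.
\begin{enumerate}
\item[(T1)] If $\gamma\leq\gamma'$ then $t_\alpha(\gamma)=t_\alpha(\gamma')\cap{}^{<\omega}\gamma$.
\item[(T2)] If $e_{\alpha'}(\iota)=\alpha$ and $\iota<\gamma$ then $t_\alpha(\gamma)=\{s\mid\langle\iota\rangle^\smallfrown s\in t_{\alpha'}(\gamma)\}$.
\item[(T3)] If $\alpha\neq\alpha'$ then $t_\alpha(\gamma)\neq t_{\alpha'}(\gamma)$ for all sufficiently large $\gamma<\lambda$.
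\end{enumerate}

A set of at most $\mu$ rows need not belong to $H(\lambda)$, but the information we need about it does.

\begin{definition}[Codes]
Let $A\s\lambda^+$ have order type $\tau<\lambda$ and increasing enumeration $\langle a_\xi\mid\xi<\tau\rangle$. A \emph{code for $A$} is a triple $(\delta,r,u)$ such that:
\begin{enumerate}
\item $\delta<\lambda$;
\item $r\colon[\tau]^2\rightarrow\delta$, and $e_{a_{\xi'}}(r(\xi,\xi'))=a_\xi$ whenever $\xi<\xi'<\tau$;
\item $u=\langle t_{a_\xi}(\delta)\mid\xi<\tau\rangle$, and this sequence is injective.
\end{enumerate}
\end{definition}

Since $\lambda$ is regular and $|\tau|<\lambda$, every such $A$ has a code by (T3). Codes are elements of $H(\lambda)$.

\begin{definition}[Exit ordinals]
For a row $\alpha$ and a model $H$, let $\ex(\alpha,H)$ be the least ordinal $\gamma\in H$ such that $t_\alpha(\gamma)\notin H$. If there is none, put $\ex(\alpha,H):=\lambda$.
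\end{definition}

By (T1), an ordinal $\gamma\in H$ satisfies $t_\alpha(\gamma)\in H$ if and only if $\gamma<\ex(\alpha,H)$.

\begin{lemma}[Monotonicity]\label{LemmaMono}
Let $(\delta,r,u)$ be a code for $A=\{a_\xi\mid\xi<\tau\}$, and let $H$ be a model which contains it.
\begin{enumerate}
\item[$(\aleph)$] For $\xi<\tau$, we have $\xi\in H$ if and only if $\ex(a_\xi,H)>\delta$.
\item[$(\beth)$] Let $\xi<\xi'<\tau$ and $\gamma<\lambda$ all belong to $H$. If $t_{a_{\xi'}}(\gamma)\in H$ then $t_{a_\xi}(\gamma)\in H$. In particular, $\ex(a_{\xi'},H)\leq\ex(a_\xi,H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(\aleph)$: The function $u\in H$ is injective, so $\xi\in H$ if and only if $u(\xi)=t_{a_\xi}(\delta)$ belongs to $H$. As $\delta\in H$, the latter is equivalent to $\delta<\ex(a_\xi,H)$.

$(\beth)$: If $\gamma\leq\delta$ then $t_{a_\xi}(\gamma)$ is definable from $u(\xi)$ and $\gamma$, by (T1). If $\gamma>\delta$ then $r(\xi,\xi')<\gamma$, so $t_{a_\xi}(\gamma)$ is definable from $t_{a_{\xi'}}(\gamma)$ and $r(\xi,\xi')$, by (T2). In both cases the parameters lie in $H$.
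\end{proof}

\subsection{The columns}
Decomposing a model of size $\mu$ into $\cf(\mu)$ smaller ones is a standard device in Shelah's work on successors of singulars \cite{Shelah}. We need a slightly finer decomposition.

Since $2^\mu=\lambda$, we may fix an enumeration $\langle z_\beta\mid\beta<\lambda\rangle$ of $H(\lambda)$. For each $\beta<\lambda$ choose models $H^\beta_{i,\eta}$, for $i,\eta<\kappa$, such that:
\begin{enumerate}
\item[(H1)] if $(i,\eta)$ lexicographically precedes $(i',\eta')$, then $H^\beta_{i,\eta}$ is both a subset and an element of $H^\beta_{i',\eta'}$;
\item[(H2)] $|H^\beta_{i,\eta}|=\mu_i$ and $\mu_i+1\s H^\beta_{i,\eta}$;
\item[(H3)] $\{z_{\beta'}\mid\beta'<\beta\}\s\bigcup_{i<\kappa}H^\beta_{i,0}$.
\end{enumerate}
To do so, write $\{z_{\beta'}\mid\beta'<\beta\}=\bigcup_{i<\kappa}Z_i$ with $|Z_i|\leq\mu_i$, and choose the models in lexicographic order, putting $Z_i$ into $H^\beta_{i,0}$. At step $(i,\eta)$ the earlier models have a union of size at most $\mu_i$, so the recursion goes through. Put
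$$H^\beta_i:=H^\beta_{i,0}\qquad\text{and}\qquad K^\beta_i:=\bigcup_{\eta<\kappa}H^\beta_{i,\eta}.$$
Then $K^\beta_i$ is a model of size $\mu_i$, and $K^\beta_j\s H^\beta_i$ for $j<i$. All these models include $\kappa^+$. By (H3):
\begin{enumerate}
\item[(H4)] for every $z\in H(\lambda)$ and all sufficiently large $\beta<\lambda$, there is $i<\kappa$ such that $z\in H^\beta_i$.
\end{enumerate}
We omit the superscript $\beta$ when the column is fixed.

\section{The failure of the balanced relation}\label{SectionBalanced}

In this section $\mu$ need not be a strong limit. Note that $\mu\cdot\kappa^+$ is an ordinal of cardinality $\mu$.

\begin{theorem}\label{ThmBalanced}
Let $\mu$ be singular of cofinality $\kappa$, with $2^\mu=\mu^+=\lambda$. There is $c\colon\lambda^+\times\lambda\rightarrow\kappa$ such that for every $A\s\lambda^+$ of order type $\mu\cdot\kappa^+$, for all sufficiently large $\beta<\lambda$,
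$$\{c(\alpha,\beta)\mid\alpha\in A\}=\kappa .$$
In particular, $\binom{\mu^{++}}{\mu^+}\nrightarrow\binom{\mu^+}{\mu^+}_2$.
\end{theorem}

\begin{proof}
Call two functions from $\kappa$ to $\lambda+1$ equivalent if they agree on a final segment of $\kappa$. Choose a representative in each class, and write $\tilde x$ for the representative of the class of $x$. For a row $\alpha$ and a column $\beta$ put
$$x^\beta_\alpha:=\langle\ex(\alpha,H^\beta_i)\mid i<\kappa\rangle .$$
Let $c_0(\alpha,\beta)$ be the largest $i$ at which $x^\beta_\alpha$ differs from its representative, or $0$ if there is no largest such $i$. Fix $h\colon\kappa\rightarrow\kappa$ which takes each value unboundedly often, and let $c:=h\circ c_0$.

Let $A=\{a_\xi\mid\xi<\mu\cdot\kappa^+\}$ be enumerated increasingly, and let $(\delta,r,u)$ be a code for $A$. Fix a column $\beta$ and $i_0<\kappa$ such that the code belongs to $H_{i_0}$. By (H4) and the choice of $h$, it suffices to show that $c_0(\cdot,\beta)$ takes every sufficiently large value $i<\kappa$ on $A$. Write $x_\xi$ for $x^\beta_{a_\xi}$.

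The ordinals $\mu\cdot\zeta$, for $\zeta<\kappa^+$, belong to every $H_j$. By Lemma~\ref{LemmaMono}$(\beth)$, for each $j\geq i_0$ the sequence $\langle x_{\mu\cdot\zeta}(j)\mid\zeta<\kappa^+\rangle$ is non-increasing, hence eventually constant. There are only $\kappa$ values of $j$, so there is $\zeta<\kappa^+$ such that
$$x_{\mu\cdot\zeta}(j)=x_{\mu\cdot(\zeta+1)}(j)\quad\text{for all } j\geq i_0 .$$
Put $x:=x_{\mu\cdot\zeta}$, and let $i\geq i_0$ be so large that $x$ and $\tilde x$ agree on $[i,\kappa)$.

Since $|H_i|<\mu_{i+1}$, we may pick $\varepsilon\in\mu_{i+1}\setminus H_i$. Let $\xi:=\mu\cdot\zeta+\varepsilon$. Then $\xi\in H_{i+1}\setminus H_i$ and $\mu\cdot\zeta<\xi<\mu\cdot(\zeta+1)$. For $j>i$, Lemma~\ref{LemmaMono}$(\beth)$ places $x_\xi(j)$ between $x_{\mu\cdot(\zeta+1)}(j)$ and $x_{\mu\cdot\zeta}(j)$. So $x_\xi(j)=x(j)=\tilde x(j)$ for all $j>i$, and $\tilde x$ is also the representative of $x_\xi$. On the other hand, Lemma~\ref{LemmaMono}$(\aleph)$ gives
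$$x_\xi(i)\leq\delta<x(i)=\tilde x(i).$$
Therefore $c_0(a_\xi,\beta)=i$.
\end{proof}

\section{The proof of Prikry's principle}\label{SectionPrikry}

In this section we assume in addition that $\mu$ is a strong limit.

The previous proof needed a set of $\mu$ rows on which the exit ordinals had already stabilized, because the coordinate $i$ was chosen after the representative $\tilde x$. In a set of order type $\mu$, stabilization is only guaranteed on blocks of size ${<}\mu$. We shall therefore fix the coordinate $i$ first, and then find a block whose rows have records that differ at $i$ and nowhere else. Subsection~\ref{SubCombs} provides the blocks. Subsection~\ref{SubColoring} defines a coloring that is sensitive to a change at any single coordinate.

\subsection{Combs}\label{SubCombs}

\begin{definition}
Let $\nu<\mu$ be an infinite regular cardinal. A \emph{$\nu$-comb of height $\gamma^*<\lambda$} is an increasing sequence of rows $\langle\alpha_\xi\mid\xi<\nu\rangle$ such that:
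\begin{enumerate}
\item[(C1)] the sequence $\langle t_{\alpha_\xi}(\gamma^*)\mid\xi<\nu\rangle$ is injective;
\item[(C2)] for each $\gamma<\gamma^*$, the sequence $\langle t_{\alpha_\xi}(\gamma)\mid\xi<\nu\rangle$ is eventually constant.
\end{enumerate}
\end{definition}

Thus the height of a comb is the least ordinal at which the traces of its rows are pairwise distinct.

\begin{lemma}\label{LemmaComb}
Let $\nu<\mu$ be an infinite regular cardinal. Every set of rows of size $(2^{2^\nu})^+$ contains a $\nu$-comb.
\end{lemma}

\begin{proof}
For distinct rows let $\Delta(\alpha,\alpha')$ be the least $\gamma$ with $t_\alpha(\gamma)\neq t_{\alpha'}(\gamma)$. By (T1), the two traces agree at $\gamma$ if and only if $\gamma<\Delta(\alpha,\alpha')$. Color a triple $\alpha<\alpha'<\alpha''$ according to whether $\Delta(\alpha,\alpha')$ is greater than, equal to, or smaller than $\Delta(\alpha',\alpha'')$. The Erd\H{o}s--Rado theorem $(2^{2^\nu})^+\rightarrow(\nu^+)^3_3$ \cite{ER} gives a homogeneous increasing sequence $\langle\alpha_\xi\mid\xi<\nu\rangle$.

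The first color would produce an infinite decreasing sequence of ordinals, so it does not occur.

Suppose the color is the second one. Given two pairs from the sequence, choose $\alpha'<\alpha''$ in the sequence above both. Two applications of homogeneity show that each of the given pairs has the value $\Delta(\alpha',\alpha'')$. So $\Delta$ is constant on the sequence, and its value $\gamma^*$ satisfies (C1) and (C2).

Suppose the color is the third one. If $\xi<\xi'<\xi''$ then $\alpha_{\xi'}$ and $\alpha_{\xi''}$ have the same trace at $\Delta(\alpha_\xi,\alpha_{\xi'})$, and so $\Delta(\alpha_\xi,\alpha_{\xi''})=\Delta(\alpha_\xi,\alpha_{\xi'})$. Hence $\Delta(\alpha_\xi,\alpha_{\xi'})$ has the same value $d_\xi$ for all $\xi'>\xi$, and $\langle d_\xi\mid\xi<\nu\rangle$ is strictly increasing. Now $\gamma^*:=\sup_{\xi<\nu}d_\xi$ satisfies (C1). If $\gamma<\gamma^*$, pick $\xi$ with $d_\xi>\gamma$. All rows from $\alpha_\xi$ on have the same trace at $\gamma$, which gives (C2).
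\end{proof}

\subsection{The coloring}\label{SubColoring}

The next lemma is Lenstra's argument from the theory of infinite hat problems; see \cite{HT}. For a function $b$ on $\kappa$, let $b[i\mapsto\eta]$ be the result of changing its value at $i$ to $\eta$.

\begin{lemma}\label{LemmaHat}
There is $\Sigma\colon{}^\kappa(\kappa+1)\rightarrow\kappa$ such that for all $b\in{}^\kappa(\kappa+1)$ and $i<\kappa$,
$$\{\Sigma(b[i\mapsto\eta])\mid\eta<\kappa\}=\kappa .$$
\end{lemma}

\begin{proof}
Fix an abelian group structure on the set $\kappa$, and a map $w\colon\kappa+1\rightarrow\kappa$ which is the identity on $\kappa$. Choose a representative $\hat b$ for the class of $b$ modulo finite changes. Let $\Sigma(b)$ be the sum, in the group, of the elements $w(b(j))-w(\hat b(j))$ for $j<\kappa$. Only finitely many of them are nonzero. For fixed $b$ and $i$, the map $\eta\mapsto\Sigma(b[i\mapsto\eta])$ is a translation of the group.
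\end{proof}

We also use the familiar diagonalization behind Sierpi\'nski-type colorings.

\begin{lemma}\label{LemmaPsi}
For all $\beta<\lambda$ and $i<\kappa$ there is $\psi^\beta_i\colon K^\beta_i\rightarrow\lambda$ with the following property. If $f\in K^\beta_i$ is a function of size $\mu_i$ with values in $\lambda$, then $\psi^\beta_i(y)=f(y)$ for some $y\in\dom(f)$.
\end{lemma}

\begin{proof}
There are at most $\mu_i$ such functions, and the domain of each is a subset of $K^\beta_i$ of size $\mu_i$. By a recursion of length at most $\mu_i$, choose pairwise distinct points $y_f\in\dom(f)$. Set $\psi^\beta_i(y_f):=f(y_f)$, and let $\psi^\beta_i$ be $0$ elsewhere.
\end{proof}

\begin{definition}[The coloring]\label{DefColoring}
Fix a column $\beta$. For a row $\alpha$ and $i<\kappa$, put $\gamma_i(\alpha):=\ex(\alpha,H_i)$. If $\gamma_i(\alpha)<\lambda$ and $t_\alpha(\gamma_i(\alpha))\in K_i$, let
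$$b_\alpha(i):=\min\{\eta<\kappa\mid t_\alpha(\gamma_i(\alpha))\in H_{i,\eta+1}\}.$$
Otherwise let $b_\alpha(i):=\kappa$. This defines $b_\alpha\in{}^\kappa(\kappa+1)$, the \emph{record} of $\alpha$ in the column $\beta$. With $p:=\Sigma(b_\alpha)$, put
$$c(\alpha,\beta):=\begin{cases}
\psi^\beta_p\bigl(t_\alpha(\gamma_p(\alpha))\bigr), & \text{if $b_\alpha(p)<\kappa$;}\\
0, & \text{otherwise.}
\end{cases}$$
\end{definition}

So the record first selects a coordinate $p$, and the color is then read from the trace at which the row exits $H_p$.

\subsection{The verification}

\begin{theorem}\label{ThmMain}
Let $\mu$ be a singular strong limit cardinal with $2^\mu=\mu^+$. Then the coloring of Definition~\ref{DefColoring} witnesses Prikry's principle at $\mu^+$.
\end{theorem}

\begin{proof}
Let $A\in[\lambda^+]^\mu$ and $\varphi\colon A\rightarrow\lambda$. After shrinking $A$ we may assume that it has order type $\mu$. Let $\langle a_\xi\mid\xi<\mu\rangle$ be its increasing enumeration, and let $(\delta,r,u)$ be a code for it.

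For $m<\kappa$ put $\chi_m:=(2^{2^{\mu_m}})^+$. Since $\mu$ is a strong limit, $\chi_m\cdot\kappa^+<\mu$. By Lemma~\ref{LemmaComb}, for each $m<\kappa$ and $\zeta<\kappa^+$ there is an increasing map
$$g_{m,\zeta}\colon\mu_m\rightarrow[\chi_m\cdot\zeta,\ \chi_m\cdot(\zeta+1))$$
such that $\langle a_{g_{m,\zeta}(\xi)}\mid\xi<\mu_m\rangle$ is a $\mu_m$-comb. We call it the comb $(m,\zeta)$. For fixed $m$ these combs lie one above another, in the order of $\zeta$. Let
$$z:=\bigl\langle(\delta,r,u),\ \langle g_{m,\zeta}\mid m<\kappa,\ \zeta<\kappa^+\rangle,\ \langle\varphi(a_\xi)\mid\xi<\mu\rangle\bigr\rangle .$$
Then $z\in H(\lambda)$. Fix a column $\beta$ and $i<\kappa$ such that $z\in H_i$. By (H4), it suffices to find $\alpha\in A$ with $c(\alpha,\beta)=\varphi(\alpha)$. Put $\nu:=\mu_{i+1}$.

We first deal with the coordinates above $i$.

\begin{claim}\label{ClaimAbove}
There is $\zeta<\kappa^+$ such that, for every $j>i$, the value $b_\alpha(j)$ is the same for all rows $\alpha$ of the comb $(i+1,\zeta)$.
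\end{claim}

\begin{proof}[Proof of claim]
Let $W$ be the union of the ranges of the maps $g_{i+1,\zeta}$, for $\zeta<\kappa^+$. Its order type is $\nu\cdot\kappa^+$, which has cofinality $\kappa^+$. Fix $j>i$. As $z\in H_j$ and $\nu\cup\kappa^+\s H_j$, we have $W\s H_j$.

By Lemma~\ref{LemmaMono}$(\beth)$, the map $\xi\mapsto\gamma_j(a_\xi)$ is non-increasing on $W$. So it has a constant value $\gamma$ on a final segment $W'$ of $W$. If $\gamma=\lambda$ then $b_{a_\xi}(j)=\kappa$ for all $\xi\in W'$. Suppose that $\gamma<\lambda$, so that $\gamma\in H_j$. Applying Lemma~\ref{LemmaMono}$(\beth)$ to the models $H_{j,\eta+1}$, we see that for $\xi<\xi'$ in $W'$,
$$t_{a_{\xi'}}(\gamma)\in H_{j,\eta+1}\ \Longrightarrow\ t_{a_\xi}(\gamma)\in H_{j,\eta+1}.$$
Hence $\xi\mapsto b_{a_\xi}(j)$ is non-decreasing on $W'$. Its values lie in $\kappa+1$ and $W'$ has cofinality $\kappa^+$, so it is eventually constant.

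Thus for each $j>i$ the map $\xi\mapsto b_{a_\xi}(j)$ is constant on a final segment of $W$. There are only $\kappa$ values of $j$, so a single final segment works for all of them. It includes the range of some $g_{i+1,\zeta}$.
\end{proof}

Fix such a $\zeta$. Write $\langle\alpha_\xi\mid\xi<\nu\rangle$ for the comb $(i+1,\zeta)$ and $\gamma^*$ for its height. The traces of its rows at $\delta$ are pairwise distinct, so $\gamma^*\leq\delta$. It follows from (T1) that $\nu$, $\gamma^*$ and the sequences
$$\langle t_{\alpha_\xi}(\gamma)\mid\xi<\nu,\ \gamma\leq\gamma^*\rangle\qquad\text{and}\qquad\langle\varphi(\alpha_\xi)\mid\xi<\nu\rangle$$
are definable from $z$, $i$ and $\zeta$. So they all belong to $H_i$. In particular, (C1) gives
\begin{equation}\tag{$\dagger$}
t_{\alpha_\xi}(\gamma^*)\in H\iff\xi\in H
\end{equation}
for every model $H\supseteq H_i$ and every $\xi<\nu$.

For $\eta<\kappa$ let $\sigma_\eta:=\sup(H_{i,\eta}\cap\nu)$. As $\nu$ is regular and $|H_{i,\eta}|<\nu$, we have $\sigma_\eta<\nu$. Since models are closed under ordinal successors, $H_{i,\eta}$ is disjoint from $[\sigma_\eta,\nu)$.

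Next we deal with the coordinates below $i$.

\begin{claim}\label{ClaimBelow}
For $\xi\in[\sigma_0,\nu)$ we have $\gamma_i(\alpha_\xi)=\gamma^*$. Moreover, for each $j<i$ the value $b_{\alpha_\xi}(j)$ is the same for all $\xi\in[\sigma_0,\nu)$.
\end{claim}

\begin{proof}[Proof of claim]
Let $\gamma\in H_i$ be an ordinal and let $\xi\in[\sigma_0,\nu)$.

Suppose that $\gamma<\gamma^*$. By (C2), the sequence $\langle t_{\alpha_\varepsilon}(\gamma)\mid\varepsilon<\nu\rangle$ is constant from some least index on. That index lies in $H_i$, hence below $\sigma_0$. So $t_{\alpha_\xi}(\gamma)$ belongs to $H_i$ and does not depend on $\xi$.

Suppose that $\gamma\geq\gamma^*$. Since $\xi\notin H_i$, $(\dagger)$ gives $t_{\alpha_\xi}(\gamma^*)\notin H_i$. By (T1), $t_{\alpha_\xi}(\gamma)\notin H_i$.

As $\gamma^*\in H_i$, these two cases show that $\gamma_i(\alpha_\xi)=\gamma^*$. Now let $j<i$. The value $b_{\alpha_\xi}(j)$ is determined by the set
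$$\{(\gamma,\eta)\in(H_j\cap\lambda)\times\kappa\mid t_{\alpha_\xi}(\gamma)\in H_{j,\eta}\}.$$
Every $H_{j,\eta}$ is a subset of $H_i$, so by the same two cases this set does not depend on $\xi$.
\end{proof}

By Claims~\ref{ClaimAbove} and~\ref{ClaimBelow}, there is $b\in{}^\kappa(\kappa+1)$ such that for all $\xi\in[\sigma_0,\nu)$ the record $b_{\alpha_\xi}$ agrees with $b$ at every coordinate other than $i$. Use Lemma~\ref{LemmaHat} to choose $\eta<\kappa$ with
$$\Sigma(b[i\mapsto\eta])=i,$$
and let $I:=[\sigma_\eta,\sigma_\eta+\mu_i)$. Then $I\s[\sigma_0,\nu)$ and $I$ is disjoint from $H_{i,\eta}$. By (H1) and (H2), $I$ is both an element and a subset of $H_{i,\eta+1}$.

Let $\xi\in I$. By Claim~\ref{ClaimBelow} and $(\dagger)$, the trace $t_{\alpha_\xi}(\gamma_i(\alpha_\xi))=t_{\alpha_\xi}(\gamma^*)$ lies in $H_{i,\eta+1}\setminus H_{i,\eta}$. So $b_{\alpha_\xi}(i)=\eta$, that is, $b_{\alpha_\xi}=b[i\mapsto\eta]$. Therefore $\Sigma(b_{\alpha_\xi})=i$, and
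$$c(\alpha_\xi,\beta)=\psi^\beta_i(t_{\alpha_\xi}(\gamma^*))\quad\text{for every }\xi\in I .$$
Finally, consider
$$f:=\{(t_{\alpha_\xi}(\gamma^*),\varphi(\alpha_\xi))\mid\xi\in I\}.$$
By (C1) this is a function of size $\mu_i$, and it belongs to $H_{i,\eta+1}\s K_i$. Lemma~\ref{LemmaPsi} gives $\xi\in I$ such that $\psi^\beta_i(t_{\alpha_\xi}(\gamma^*))=\varphi(\alpha_\xi)$. For this $\xi$ we have $c(\alpha_\xi,\beta)=\varphi(\alpha_\xi)$, as required.
\end{proof}

\begin{corollary}\label{CorGCH}
Assume \textsf{GCH}. For every singular cardinal $\mu$,
$$\binom{\mu^{++}}{\mu^+}\nrightarrow\sq{\mu}{\mu^+}_{\mu^+}.$$
In particular, both relations in $(*)$ fail.
\end{corollary}

\begin{remark}
Neither side of the rectangle can be made smaller. On the one hand, $2^\mu<\mu^{++}$ implies $\binom{\mu^{++}}{\mu^+}\rightarrow\binom{\mu^{++}}{\mu}_2$ by the pigeonhole principle. On the other hand, consider Tsukuura's Prikry extension of Laver's model \cite{Tsukuura}. There $\mu$ is a singular strong limit, $2^\mu=\mu^+$, and $\binom{\mu^{++}}{\mu^+}\rightarrow\binom{\nu}{\mu^+}_\mu$ holds for every $\nu<\mu$.
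\end{remark}

\section{Ordinary partition relations and saturated ideals}\label{SectionApplications}

\subsection{The exact ordinal goal}
We use two published results. The first is the balanced extension of the Erd\H{o}s--Rado theorem.

\begin{theorem*}[Baumgartner--Hajnal--Todor\v{c}evi\'c \cite{BHT}]
If $\lambda$ is regular and uncountable, $k<\omega$ and $2^{|\xi|}<\lambda$, then $(2^{<\lambda})^+\rightarrow(\lambda+\xi)^2_k$.
\end{theorem*}

The second is Todor\v{c}evi\'c's function $\rho$ \cite[\S9.1]{Walks}. For every regular $\lambda$ there is $\rho\colon[\lambda^+]^2\rightarrow\lambda$ such that for all $\xi<\alpha<\alpha'<\lambda^+$ and $\beta<\lambda$:
\begin{enumerate}
\item $|\{\varepsilon<\alpha\mid\rho(\varepsilon,\alpha)\leq\beta\}|<\lambda$;
\item $\rho(\xi,\alpha')\leq\max\{\rho(\xi,\alpha),\rho(\alpha,\alpha')\}$;
\item $\rho(\xi,\alpha)\leq\max\{\rho(\xi,\alpha'),\rho(\alpha,\alpha')\}$.
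\end{enumerate}

\begin{lemma}\label{LemmaRho}
Let $A\in[\lambda^+]^\mu$ and $\beta_0<\lambda$. For all but at most $\mu$ ordinals $\xi<\min(A)$, the map $\alpha\mapsto\rho(\xi,\alpha)$ is constant on $A$, with a value above $\beta_0$.
\end{lemma}

\begin{proof}
Fix $\alpha'>\sup(A)$ below $\lambda^+$. By increasing $\beta_0$ we may assume that $\rho(\alpha,\alpha')\leq\beta_0$ for all $\alpha\in A$. By (1), all but at most $\mu$ ordinals $\xi<\min(A)$ satisfy $\rho(\xi,\alpha')>\beta_0$. For such $\xi$, (2) and (3) give $\rho(\xi,\alpha)=\rho(\xi,\alpha')$ for every $\alpha\in A$.
\end{proof}

\begin{theorem}\label{ThmOrdinary}
Let $\mu$ be singular of cofinality $\kappa$, with $2^\mu=\mu^+$.
\begin{enumerate}
\item[$(\aleph)$] $\mu^{++}\nrightarrow[\mu^++\mu\cdot\kappa^+]^2_\kappa$.
\item[$(\beth)$] If $\mu$ is a strong limit then $\mu^{++}\nrightarrow[\mu^++\mu]^2_{\mu^+}$.
\item[$(\gimel)$] If $\mu$ is a strong limit and $2\leq k<\omega$, then $\mu^{++}\rightarrow(\alpha)^2_k$ holds if and only if $\alpha<\mu^++\mu$.
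\end{enumerate}
\end{theorem}

\begin{proof}
$(\aleph)$ and $(\beth)$: Let $c$ be given by Theorem~\ref{ThmBalanced} or Theorem~\ref{ThmMain}, and let $\tau$ be $\mu\cdot\kappa^+$ or $\mu$, respectively. For $\xi<\alpha<\lambda^+$ put
$$d(\xi,\alpha):=c(\alpha,\rho(\xi,\alpha)).$$
A set of order type $\lambda+\tau$ has the form $B\cup A$, where $|B|=\lambda$, $A$ has order type $\tau$ and $B\s\min(A)$. Fix a color $\varepsilon$. There is $\beta_0<\lambda$ such that $c(\cdot,\beta)$ takes the value $\varepsilon$ on $A$ whenever $\beta>\beta_0$. By Lemma~\ref{LemmaRho}, there are $\xi\in B$ and $\beta>\beta_0$ such that $d(\xi,\alpha)=c(\alpha,\beta)$ for all $\alpha\in A$. Hence $d(\xi,\alpha)=\varepsilon$ for some $\alpha\in A$.

$(\gimel)$: The relation fails for $\alpha\geq\mu^++\mu$ by $(\beth)$. For the converse, note that $2^{<\lambda}=\lambda$ and that $2^{|\xi|}<\lambda$ for every $\xi<\mu$. So the theorem of Baumgartner, Hajnal and Todor\v{c}evi\'c applies.
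\end{proof}

\begin{corollary}
Under \textsf{GCH}, $\aleph_{\omega+2}\rightarrow(\alpha)^2_2$ if and only if $\alpha<\aleph_{\omega+1}+\aleph_\omega$.
\end{corollary}

\subsection{Ideals and ultrafilters}
Call a proper ideal $\mathcal I$ on $\lambda$ \emph{uniform} if it contains the bounded subsets of $\lambda$. It is \emph{$(\lambda^+,\theta,\nu)$-saturated} if every sequence of $\lambda^+$ many $\mathcal I$-positive sets has a subsequence of length $\theta$ in which any $\nu$ terms have an $\mathcal I$-positive intersection. Laver's \emph{strongly saturated} ideals on $\mu^+$ are $(\mu^{++},\mu^{++},\mu)$-saturated. The next result requires neither completeness nor normality.

\begin{theorem}\label{ThmIdeals}
Let $\mu$ be singular with $2^\mu=\mu^+$, and let $\mathcal I$ be a uniform ideal on $\mu^+$.
\begin{enumerate}
\item[$(\aleph)$] $\mathcal I$ is not $(\mu^{++},\mu^+,\mu)$-saturated. In particular, it is not strongly saturated.
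\item[$(\beth)$] If $\mu$ is a strong limit, then there is a sequence of $\mu^{++}$ many $\mathcal I$-positive sets in which any $\mu$ terms have a bounded intersection. So $\mathcal I$ is not even $(\mu^{++},\mu,\mu)$-saturated.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $c$ and $\tau$ be as in the previous proof. For each row $\alpha$ put
$$X^0_\alpha:=\{\beta<\lambda\mid c(\alpha,\beta)=0\}\qquad\text{and}\qquad X^1_\alpha:=\lambda\setminus X^0_\alpha .$$
One of these two sets is $\mathcal I$-positive. So there are $\ell<2$ and $S\in[\lambda^+]^{\lambda^+}$ such that $X^\ell_\alpha\notin\mathcal I$ for all $\alpha\in S$. If $A\s S$ has order type $\tau$, then $c(\cdot,\beta)$ takes both values $0$ and $1$ on $A$ for all sufficiently large $\beta$. Hence $\bigcap_{\alpha\in A}X^\ell_\alpha$ is bounded in $\lambda$.

For $(\aleph)$, every subset of $S$ of size $\lambda$ contains a set of order type $\mu\cdot\kappa^+$, and such a set has size $\mu$. For $(\beth)$, every subset of $S$ of size $\mu$ contains a set of order type $\mu$.
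\end{proof}

Applying Clause~$(\beth)$ to maximal ideals yields:

\begin{corollary}
Let $\mu$ be a singular strong limit cardinal with $2^\mu=\mu^+$. Every uniform ultrafilter on $\mu^+$ has a subfamily of size $\mu^{++}$ in which any $\mu$ members have a bounded intersection.
\end{corollary}

Normal filters behave in the opposite way under the same hypothesis. By a theorem of Galvin \cite{BHM}, among any $\mu^{++}$ members of a normal filter on $\mu^+$ there are $\mu^+$ whose intersection is in the filter.

\section{Open problems}\label{SectionOpen}

\subsection{Cardinal arithmetic}
We used $2^\mu=\mu^+$ only to obtain (H4) in the construction of the colorings, but we do not see how to proceed without it. If $2^\mu>\mu^+$ then most codes belong to no column.

\begin{question}
Is either relation in $(*)$ consistent for a singular $\mu$ with $2^\mu>\mu^+$?
\end{question}

\subsection{Singular cardinals which are not strong limits}
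In Theorem~\ref{ThmMain}, the strong limit hypothesis serves only to find combs. Without it we still have Theorem~\ref{ThmBalanced}, where the set of rows must have order type $\mu\cdot\cf(\mu)^+$ rather than $\mu$.

\begin{question}
Let $\mu$ be singular but not a strong limit, and assume that $2^\mu=\mu^+$. Must Prikry's principle hold at $\mu^+$?
\end{question}

\end{document}
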